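# Bohr's formula with a power-saving remainder for Schrödinger operators with polynomial fields and for analytic sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the eigenvalue asymptotics of every Schrödinger operator on $\mathbb R^n$ that has discrete spectrum, a polynomial magnetic potential, and a polynomial electric potential bounded below. No homogeneity or nondegeneracy is assumed. The counting function is $\lambda^aP(\log\lambda)+O(\lambda^{a-\eta})$, where $a$ is rational, $\eta>0$, and $P$ is a polynomial whose leading coefficient is an integrated density of states. We obtain an expansion of the same form for real-analytic sub-Laplacians on closed manifolds.

## 1. Introduction

We study the eigenvalue counting function $N(\lambda)$ of
$$H=\sum_{j=1}^n(-i\partial_j-A_j)^2+V\qquad\text{on }L^2(\mathbb R^n),$$
where $A_j$ and $V\ge0$ are real polynomials. The magnetic field is $B=dA$. The known results fall into four groups.

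I. *Regular fields.* If $B=0$ and $V$ grows regularly, then Bohr's formula holds:
$$N(\lambda)\sim\frac{\omega_n}{(2\pi)^n}\int(\lambda-V(x))_+^{n/2}\,dx .\tag{1.1}$$
Here $\omega_n$ is the volume of the unit ball; see [Roz, BDY]. The magnetic counterpart is due to Colin de Verdière [CdV]. Sharp remainders are known under ellipticity assumptions [HR, Iv].

II. *Special degenerate fields.* The spectrum can be discrete although the integral in (1.1) is infinite. Simon [Si] found $N(\lambda)\sim\pi^{-1}\lambda^{3/2}\log\lambda$ for $V=x^2y^2$. Other structured degeneracies are treated in [Ro, So, Iv, CR].

III. *General polynomials.* Put
$$\Psi(x)=\sum_{\beta}\Big(|\partial^\beta V(x)|+\sum_{j<k}|\partial^\beta B_{jk}(x)|\Big)^{1/(|\beta|+2)}.$$
The spectrum is discrete exactly when $\Psi\to\infty$ [HM]. In that case $N(\lambda)$ has the order of magnitude of $\lambda^{n/2}|\{\Psi\le\sqrt\lambda\}|$ [Fe, MN]. Boyarchenko and Levendorskiĭ [BL] conjectured formulas for the leading term when the fields are quasi-homogeneous, and verified them in many cases. To our knowledge, even the existence of a leading coefficient has remained open for general polynomials.

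IV. *Sub-Laplacians.* Métivier [Me] proved a Weyl law in the equiregular case, and Fefferman and Phong [FP] found the order of magnitude in general. Colin de Verdière, Hillairet and Trélat [CHT] obtained leading terms $C\lambda^a(\log\lambda)^b$ for wide classes of singular structures. They pass through the heat trace and Karamata's theorem, which gives only the top term of $N(\lambda)$.

We settle problem III for all polynomial fields, with all logarithmic terms and a power-saving remainder. In setting IV, our contribution is the lower logarithmic terms and the remainder, for all analytic structures.

The method comes from Chen, Molchanov and Teplyaev [CMT], who prove Bohr's formula on fractal spaces built from congruent cells. They bracket $N(\lambda)$ between sums of one-cell counting functions, and control these sums through the distribution function of the potential. We make two changes.

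- Our cells are $L$ wavelengths wide, and $L$ grows like a small power of $\lambda$.
- We do not replace the field on a cell by a constant. We keep the whole rescaled polynomial, so the distribution function becomes a measure on a space of polynomials.

The idea that a rescaled limit of such a measure should govern the asymptotics is due to [BL], who use coadjoint orbits. We rescale by the dilations under which $H$ is covariant, and we do not assert the literal formulas conjectured there. The use of resolution of singularities for power-log asymptotics is classical [At, CLT].

## 2. Main results

### 2.1 Spectral asymptotics of $H$

Fix $n\ge1$ and $d\ge0$. Let $\mathcal P$ be the space of *fields* $v=(B,V)$, where $B$ is a closed 2-form and $V$ is a function, both real and polynomial of degree at most $d$. Let $\mathcal P_+$ be the closed cone defined by $V\ge0$. To $v$ we attach
$$A_k(y)=\int_0^1\sum_jB_{jk}(ty)\,ty_j\,dt,\qquad h_v[u]=\int|(-i\nabla-A)u|^2+V|u|^2 .$$
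Then $dA=B$, and any other gauge gives a unitarily equivalent operator.

Let $Q_L=(-L/2,L/2)^n$. For a cube $Q$, the functions $N^\wedge(v,Q,\lambda)$ and $N^\vee(v,Q,\lambda)$ count the Dirichlet and Neumann eigenvalues of $h_v$ on $Q$ that are at most $\lambda$. Translations and dilations act on the coefficients of a field by
$$(\tau_xv)(y)=v(x+y),\qquad(\delta_rv)(y)=r^2v(ry).$$
A change of variables and of gauge gives
$$N^{\rm b}(v,x+rQ,\lambda)=N^{\rm b}(\delta_r\tau_xv,Q,r^2\lambda),\qquad{\rm b}\in\{\wedge,\vee\}.\tag{2.1}$$

**Assumption 2.1.** The field $w$ of $H$ belongs to $\mathcal P_+$, and $\partial_ew\ne0$ for every nonzero $e\in\mathbb R^n$.

The second condition is necessary for discrete spectrum, and Lemma 3.2 shows that it is sufficient. A potential that is only bounded below is handled by adding a constant.

The *distribution of the local fields at energy $\lambda$* is the measure $\mu_\lambda$ on $\mathcal P_+$ given by
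$$\int\phi\,d\mu_\lambda=\lambda^{n/2}\int_{\mathbb R^n}\phi(\delta_{1/\sqrt\lambda}\,\tau_xw)\,dx .$$

**Theorem 2.2 (Limiting distribution).** *Under Assumption 2.1 there are a rational number $a>n/2$, an integer $0\le b\le n-1$, and a nonzero Radon measure $\mu_\infty$ on $\mathcal P_+$ such that*
$$\lambda^{-a}(\log\lambda)^{-b}\mu_\lambda\to\mu_\infty\quad\text{vaguely as }\lambda\to\infty.$$
*The measure $\mu_\infty$ is translation invariant, and $\mu_\infty(\delta_tE)=t^{2a-n}\mu_\infty(E)$. Moreover, $|\{\Psi\le R\}|\sim cR^{2a-n}(\log R)^b$ for some $c>0$.*

**Theorem 2.3 (Bohr's formula).** *Under Assumption 2.1 there are $\eta>0$ and a polynomial $P$ of degree $b$ such that*
$$N(\lambda)=\lambda^aP(\log\lambda)+O(\lambda^{a-\eta}).$$
*The leading coefficient of $P$ is*
$$\mathcal N_\infty=\lim_{L\to\infty}L^{-n}\int N^\wedge(v,Q_L,1)\,\mu_\infty(dv)\in(0,\infty).\tag{2.2}$$

Thus $\mathcal N_\infty$ is the integrated density of states, at energy $1$, of the stationary family of operators described by $\mu_\infty$.

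### 2.2 Sub-Riemannian version

**Theorem 2.4.** *Let $M$ be a closed connected real-analytic $n$-manifold with a smooth positive density $\omega$. Let $X_1,\dots,X_m$ be real-analytic vector fields satisfying Hörmander's bracket condition. Then the counting function of $\mathcal L=\sum_jX_j^*X_j$ on $L^2(M,\omega)$ satisfies*
$$N(\lambda)=\lambda^aP(\log\lambda)+O(\lambda^{a-\eta}),$$
*where $a>0$ is rational, $\eta>0$, and $P$ is a polynomial of degree at most $n$ with positive leading coefficient.*

**Remark 2.5.** The exponent $\eta$ is not optimized. Where the microlocal results of [HR, Iv] apply, they give better remainders.

### 2.3 An illustration

**Example 2.6 (A curved valley).** Let $B=0$ and $V=(x_2-p(x_1))^2$, where $p$ is monic of degree $k\ge2$. The integral in (1.1) is infinite. Put
$$r=\lambda^{-1/2},\qquad s=r(x_2-p(x_1)),\qquad q=r^2p'(x_1),\qquad\sigma=1/(k-1).$$
The local field is bounded exactly when $s$ and $q$ are bounded, and it then equals $(s-qy_1)^2+o(1)$.

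Changing variables gives $a=3/2+\sigma$ and $b=0$. It also shows that $\mu_\infty$ is the image of $2\sigma k^{-\sigma}q^{\sigma-1}dq\,ds$, $q>0$, under $(s,q)\mapsto(s-qy_1)^2$. The density of states of these harmonic oscillators, integrated over $s$, is $\frac q\pi\sum_{j\ge0}(1-(2j+1)q)_+^{1/2}$. Hence
$$\mathcal N_\infty=\frac{2\sigma k^{-\sigma}}{\pi}\,\frac{\Gamma(1+\sigma)\Gamma(3/2)}{\Gamma(5/2+\sigma)}\sum_{j\ge0}(2j+1)^{-1-\sigma}.$$
For $k=2$ this gives $N(\lambda)=\frac\pi{30}\lambda^{5/2}+O(\lambda^{5/2-\eta})$.

Section 3 contains the bracketing argument. Section 4 analyzes $\mu_\lambda$ and proves Theorems 2.2 and 2.3. Section 5 proves Theorem 2.4, and Section 6 gives further examples.

## 3. Bohr's formula by bracketing

Choose a basis of $\mathcal P$ consisting of homogeneous fields. Then $\delta_r$ multiplies the $i$-th coordinate by $r^{k_i}$, where $2\le k_i\le d+2$. Let $|v|$ be the largest coordinate in absolute value. We have
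$$|\tau_yv|\le C(1+|y|)^d|v|,\qquad r^{d+2}|v|\le|\delta_rv|\le r^2|v|\quad(0<r\le1).\tag{3.1}$$

Let $v,v'\in\mathcal P_+$ and $L\ge1$. On $Q_L$, their magnetic and electric potentials differ by at most $\zeta=CL^{d+1}|v-v'|$. So every $u\in H^1(Q_L)$ with $\|u\|_2=1$ satisfies
$$h_{v'}[u]\le h_v[u]+2\zeta\,h_v[u]^{1/2}+\zeta^2+\zeta.\tag{3.2}$$

### 3.1 Cells carrying a large field

Let $E^\vee(v)$ be the lowest Neumann eigenvalue of $h_v$ on $Q_1$. The next lemma is a form of the uncertainty principle of [Fe].

**Lemma 3.1.** *If $v\in\mathcal P_+$ and $|v|>1$, then $E^\vee(v)\ge c|v|^{2/(d+2)}$.*

*Proof.* By (3.2), $E^\vee$ is continuous. Suppose that $E^\vee(v)=0$. A ground state then satisfies $du=iAu$, so it is smooth and has constant nonzero modulus. Differentiating again gives $B=0$. Also $\int_{Q_1}V=0$, so $V=0$. Thus $E^\vee$ has a positive minimum on each compact subset of $\mathcal P_+\setminus\{0\}$.

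For a dyadic subcube $Q\subset Q_1$ with center $x$ and side $r$, put $v_Q=\delta_r\tau_xv$. By (3.1),
$$cr^{d+2}|v|\le|v_Q|\le Cr^2|v|,$$
and $|v_{Q'}|\ge c_0|v_Q|$ for each child $Q'$ of $Q$.

Subdivide $Q_1$, stopping at the first cubes with $|v_Q|\le1$. There are finitely many stopping cubes. Each satisfies $c_0\le|v_Q|\le1$ and $r^{-2}\ge c|v|^{2/(d+2)}$. By (2.1), its lowest Neumann eigenvalue is $r^{-2}E^\vee(v_Q)\ge cr^{-2}$. Neumann bracketing completes the proof. ∎

**Lemma 3.2.** *Under Assumption 2.1, the map $x\mapsto\tau_xw$ is proper, and $H$ has discrete spectrum.*

*Proof.* Suppose that $\tau_{x_m}w$ is bounded while $|x_m|\to\infty$. Choose linear coordinates $(x',x'')$ such that $x'$ is a basis of the linear forms that are bounded along $(x_m)$. There is at least one coordinate $x''$.

Let $p$ be a derivative, of any order, of a component of $w$. We show by induction on its degree that $p$ does not depend on $x''$. The first derivatives of $p$ do not, so $p=p_0(x')+\ell(x'')$ with $\ell$ linear. Both $p$ and $p_0$ are bounded along $(x_m)$, so $\ell=0$. Therefore $w$ does not depend on $x''$, contradicting Assumption 2.1.

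By Lemma 3.1, only finitely many cubes of the unit grid have a Neumann eigenvalue at most a given $\lambda$. Neumann bracketing gives $N(\lambda)<\infty$. ∎

### 3.2 Bohr's asymptotic function

Let $E_j(v,L)$ be the Dirichlet eigenvalues of $h_v$ on $Q_L$. For $L\ge2$, let $f_L$ be the continuous function that equals $1$ on $(-\infty,1-1/L]$, vanishes on $[1,\infty)$, and is affine in between. Define
$$\phi_L(v)=L^{-n}\sum_jf_L(E_j(v,L)),\qquad g_L(\lambda)=\int\phi_L\,d\mu_\lambda .$$
The function $g_L$ replaces the integral in (1.1). By construction,
$$L^{-n}N^\wedge(v,Q_L,1-1/L)\le\phi_L(v)\le L^{-n}N^\wedge(v,Q_L,1).\tag{3.3}$$

**Lemma 3.3.** *On $\mathcal P_+$, the function $\phi_L$ is bounded by $C$, vanishes for $|v|\ge CL^d$, and has Lipschitz constant at most $CL^{d+2}$.*

*Proof.* The diamagnetic inequality [CFKS] bounds the modulus of the Dirichlet heat kernel by the free heat kernel. Hence
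$$N^\wedge(v,Q_L,1)\le e\sum_je^{-E_j(v,L)}\le e(4\pi)^{-n/2}L^n.$$

Suppose that $E_1(v,L)\le1$. Extend the ground state by zero and split its energy over the unit grid. This gives $E^\vee(\tau_yv)\le1$ for some $|y|\le CL$. Lemma 3.1 and (3.1) then give $|v|\le CL^d$.

For the Lipschitz bound we may assume that $\zeta\le1$ in (3.2). If one of $E_j(v,L)$ and $E_j(v',L)$ is at most $1$, the min-max principle shows that they differ by at most $4\zeta$. There are at most $CL^n$ such indices, and $|f_L'|\le L$. Thus $|\phi_L(v)-\phi_L(v')|\le CL\zeta$. ∎

### 3.3 The bracket

**Proposition 3.4.** *There is $L_0=L_0(n)$ such that, for $L\ge L_0$, $\varepsilon=L^{-1/2}$ and $\lambda>0$,*
$$g_L(\lambda)\le N(\lambda),\qquad N((1-\varepsilon)\lambda)\le(1+\varepsilon)\,g_L(\lambda).$$

*Proof.* Put $\ell=L/\sqrt\lambda$ and
$$D(E)=\ell^{-n}\int N^\wedge(w,x+Q_\ell,E)\,dx.$$
By (2.1) and (3.3), $D((1-1/L)\lambda)\le g_L(\lambda)\le D(\lambda)$.

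For each $z$, Dirichlet bracketing gives
$$\sum_{x\in z+\ell\mathbb Z^n}N^\wedge(w,x+Q_\ell,\lambda)\le N(\lambda).$$
Averaging over $z$ yields $D(\lambda)\le N(\lambda)$.

For the other inequality we let the cells overlap. Put $\xi=L^{-2/3}$. For $x\in z+(1-\xi)\ell\,\mathbb Z^n$, choose real cutoffs $\chi_x$ supported in $x+Q_\ell$ with
$$\sum_x\chi_x^2=1,\qquad\sum_x|\nabla\chi_x|^2\le C(\xi\ell)^{-2}=CL^{-2/3}\lambda.$$
The IMS formula [CFKS] states that
$$h_w[u]=\sum_xh_w[\chi_xu]-\int\sum_x|\nabla\chi_x|^2|u|^2.$$
The map $u\mapsto(\chi_xu)_x$ is an isometry. So the min-max principle, followed by averaging over $z$, gives
$$N(E)\le(1-\xi)^{-n}D(E+CL^{-2/3}\lambda).$$
Take $E=(1-\varepsilon)\lambda$. For large $L$ we have $(1-\xi)^{-n}\le1+\varepsilon$ and $E+CL^{-2/3}\lambda\le(1-1/L)\lambda$. ∎

### 3.4 From brackets to a remainder

**Lemma 3.5.** *Let $a,K>0$, let $b\ge0$ be an integer, and suppose that $0\le N(\lambda)\le C\lambda^a\log^b\lambda$ for large $\lambda$. Assume that for each large $L$ there is a polynomial $P_L$ of degree at most $b$ such that, with $\varepsilon=L^{-1/2}$ and for all $\lambda\ge L^K$,*
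$$\frac{N((1-\varepsilon)\lambda)}{\lambda^a}-C\varepsilon\log^b\lambda\le P_L(\log\lambda)\le\frac{N((1+\varepsilon)\lambda)}{\lambda^a}+C\varepsilon\log^b\lambda .\tag{3.4}$$
*Here $C$ is independent of $L$. Then $P_L$ converges to a polynomial $P$, and $N(\lambda)=\lambda^aP(\log\lambda)+O(\lambda^{a-\eta})$ for every $\eta<1/(2K)$.*

*Proof.* By (3.4), $|P_L(s)|\le Cs^b$ for $s\ge K\log L$. Equivalence of norms for polynomials on $[s,2s]$ gives the same bound for $P_L'$. Applying (3.4) at $\lambda/(1\pm\varepsilon)$, we obtain
$$|\lambda^{-a}N(\lambda)-P_L(\log\lambda)|\le CL^{-1/2}\log^b\lambda\qquad(\lambda\ge2L^K).\tag{3.5}$$

Let $L\le L'\le2L$ and $s_0=\log(2(2L)^K)$. By (3.5), $P_L-P_{L'}$ is $O(L^{-1/2}\log^bL)$ on $[s_0,2s_0]$. Its coefficients therefore satisfy the same bound. Summing over dyadic values of $L$ shows that $P_L\to P$, with coefficient errors $O(L^{-1/2}\log^bL)$. Finally, take $L=(\lambda/2)^{1/K}$ in (3.5). ∎

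## 4. The distribution of the local fields

### 4.1 An expansion for Hölder test functions

Let $\Omega$ be a closed connected real-analytic manifold of dimension $D$, with an analytic Riemannian volume. Let $\mathcal A$ be the class of functions $u_0\prod_{i\ge1}|u_i|^{q_i}$, where the product is finite, the $u_i$ are analytic, $u_i\not\equiv0$ for $i\ge1$, and $q_i\in\mathbb Q$. These functions are considered off the zero sets of the $u_i$ with $i\ge1$.

We use Hironaka's theorem [Hi, BM] in the following form. Given finitely many nonzero analytic functions on $\Omega$, there are a closed analytic manifold $\widetilde\Omega$ and an analytic map $\pi:\widetilde\Omega\to\Omega$ with two properties.

- The map $\pi$ is a diffeomorphism between the complements of closed null sets.
- Each point of $\widetilde\Omega$ is the center of a chart in which the pulled-back functions and the Jacobian of $\pi$ are monomials times nonvanishing analytic functions.

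**Proposition 4.1.** *Let $\mathfrak m$ be a measure on $\Omega$ whose density is a nonzero element of $\mathcal A$. Let $\varrho\in\mathcal A$ satisfy $\inf\varrho>0$. Let $\theta$ be a bounded map with components in $\mathcal A$, and let $\Sigma$ be the closure of its range. Assume that $\mathfrak m\{\varrho\le R\}<\infty$ for all $R$, and that $\int\varrho^{-s}d\mathfrak m=\infty$ for some $s>0$.*

*Then there are a rational $\alpha>0$, an integer $0\le b\le D-1$, constants $\gamma,C>0$, and a finite nonzero measure $\nu$ on $\Sigma$ with the following property. Let $\Phi:[0,\infty)\times\Sigma\to\mathbb R$ vanish for $t\ge1$ and have $\frac12$-Hölder constant at most $\mathsf M$. Then there is a polynomial $P_\Phi$ of degree at most $b$ such that*
$$\Big|r^\alpha\int\Phi(r\varrho,\theta)\,d\mathfrak m-P_\Phi(\log(1/r))\Big|\le C\,\mathsf M\,r^\gamma\qquad(0<r\le1).$$
*Its coefficient of degree $b$ is $\iint\Phi(t,\vartheta)\,t^{\alpha-1}dt\,\nu(d\vartheta)$.*

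*Proof.* **Step 1: monomial charts.** Resolve all the analytic functions that define the data. Cover $\widetilde\Omega$ by finitely many coordinate boxes $(-1,1)^D$ whose charts extend beyond their closures. Choose a smooth partition of unity whose members are positive at the centers of their boxes. Split each box into orthants.

This writes $\mathfrak m$ as a finite sum of images of measures on $(0,1)^D$ of the form
$$J(y)\,y^{-\beta}\,\frac{dy}y,\qquad\frac{dy}y=\prod_i\frac{dy_i}{y_i}.$$
Here $\beta\in\mathbb Q^D$, the function $J\ge0$ is smooth on $[0,1]^D$, and $J(0)>0$.

In each chart $\varrho=e(y)y^{-\kappa}$, with $e$ smooth and positive on $[0,1]^D$. Since $\inf\varrho>0$, the rational exponents $\kappa_i$ are nonnegative. Each nonzero component of $\theta$ is a nonvanishing smooth function times a monomial with rational exponents. Boundedness forces these exponents to be nonnegative, so $\theta$ is Hölder on $[0,1]^D$.

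If $\kappa_i=0$, then $\beta_i<0$. Otherwise, letting $y_i\to0$ with the other variables in a small fixed interval near $0$ would give $\mathfrak m\{\varrho\le R\}=\infty$ for some $R$. Since $\int\varrho^{-s}d\mathfrak m=\infty$, some chart has an index with $\beta_i\ge s\kappa_i>0$. Thus
$$\alpha=\max\{\beta_i/\kappa_i:\kappa_i>0\},$$
with the maximum taken over all charts, is a positive rational number. In each chart put
$$\sigma=\alpha\kappa-\beta\ge0,\qquad S=\{i:\sigma_i=0\}.$$
Note that $\kappa_i>0$ for $i\in S$. Let $b+1$ be the largest value of $|S|$.

**Step 2: separating the variables in $S$.** The contribution of one chart to $r^\alpha\int\Phi(r\varrho,\theta)\,d\mathfrak m$ is
$$\int G(ry^{-\kappa},y)\,y^\sigma\frac{dy}y,\qquad G(t,y)=t^\alpha\,\Phi(te(y),\theta(y))\,J(y).$$
Let $\Pi_i$ set $y_i=0$ in the second argument of $G$. Then
$$G=\sum_{T\subset S}G_T,\qquad G_T=\prod_{i\in T}(1-\Pi_i)\prod_{i\in S\setminus T}\Pi_i\,G.$$
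For each $i\in T$, Hölder continuity bounds $|G_T|$ by $C\mathsf M\,t^\alpha$ times a fixed positive power of $y_i$. Taking a geometric mean over $i$, we find $h>0$ such that
$$|G_T(t,y)|\le C\mathsf M\,t^\alpha\,\mathbf 1_{t\le C}\prod_{i\in T}y_i^h .\tag{4.1}$$

Put $U=S\setminus T$ and $z=(y_i)_{i\notin U}$. The function $G_T$ depends only on $t$ and $z$. In the measure
$$m_T(dz)=z^\sigma\prod_{i\in T}z_i^h\,\frac{dz}z$$
every variable has a positive exponent. We may therefore fix $0<\gamma<\alpha$ such that $\int z^{-\gamma\kappa}\,m_T(dz)<\infty$ for all charts and all $T$. Products over empty index sets are understood to be $1$.

**Step 3: integration.** If $U=\emptyset$, use $t^\alpha\mathbf 1_{t\le C}\le Ct^\gamma$ in (4.1). The contribution of $G_T$ is then $O(\mathsf Mr^\gamma)$.

Suppose that $|U|=j+1\ge1$. The image of $\prod_{i\in U}dy_i/y_i$ under $u=\prod_{i\in U}y_i^{\kappa_i}$ is $c_U(\log(1/u))^j\,du/u$ on $(0,1)$, where $c_U>0$. Substituting $t=r/(uz^\kappa)$, we find that $G_T$ contributes
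$$c_U\int z^\sigma\frac{dz}z\int_{r/z^\kappa}^\infty G_T(t,z)\Big(\log\frac{tz^\kappa}r\Big)^j\frac{dt}t .$$
By (4.1), extending the inner integral down to $0$ changes this by at most
$$C\mathsf M\int m_T(dz)\int_0^{r/z^\kappa}t^\gamma\Big|\log\frac{tz^\kappa}r\Big|^j\frac{dt}t\le C\mathsf M\,r^\gamma.$$
The extended integral converges absolutely. It is a polynomial in $\log(1/r)$ of degree at most $j\le b$.

Degree $b$ can occur only when $T=\emptyset$ and $|S|=b+1$. The corresponding coefficient is
$$c_S\int J(0,z)\,e(0,z)^{-\alpha}z^\sigma\frac{dz}z\int_0^\infty\Phi(t,\theta(0,z))\,t^{\alpha-1}dt.$$
Summing over these charts defines $\nu$. It is nonzero because $J(0)>0$. ∎

### 4.2 Proofs of the main theorems

*Proof of Theorem 2.2.* Let $q$ be a common multiple of the $k_i$, and put $\langle v\rangle=(\sum_iv_i^{2q/k_i})^{1/(2q)}$. Then $\langle\delta_tv\rangle=t\langle v\rangle$.

View $\mathbb R^n$ as a subset of $\Omega=S^n$ by stereographic projection. Take
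$$\mathfrak m=dx,\qquad\varrho(x)=\langle\tau_xw\rangle,\qquad\theta(x)=\delta_{1/\varrho(x)}\tau_xw.$$
These data belong to $\mathcal A$, and $\Sigma\subset\{v\in\mathcal P_+:\langle v\rangle=1\}$. The function $\varrho$ is positive, grows at most polynomially, and is proper by Lemma 3.2. So Proposition 4.1 applies.

Put $a=(n+\alpha)/2$. Let $\mu_\infty$ be the image of $2^{-b}t^{\alpha-1}dt\,\nu(d\vartheta)$ under $(t,\vartheta)\mapsto\delta_t\vartheta$. It is nonzero and has the stated homogeneity.

Let $\phi$ be a function on $\mathcal P_+$ with Lipschitz constant $\mathsf M$ that vanishes for $\langle v\rangle\ge R$, where $R\ge1$. Apply the proposition with $\Phi(t,\vartheta)=\phi(\delta_{Rt}\vartheta)$ and $r=1/(R\sqrt\lambda)$. For $\lambda\ge1$ we obtain
$$\Big|\lambda^{-a}\int\phi\,d\mu_\lambda-P_\phi(\log\lambda)\Big|\le C\,\mathsf M\,R^{\alpha+d+2}\lambda^{-\gamma/2}.\tag{4.2}$$
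Here $P_\phi$ has degree at most $b$, and its coefficient of degree $b$ is $\int\phi\,d\mu_\infty$. This proves vague convergence.

Each $\mu_\lambda$ is translation invariant, because $\tau_y\delta_r\tau_x=\delta_r\tau_{x+ry}$. Hence so is $\mu_\infty$.

Finally, $\Psi(x)=\psi(\tau_xw)$, where $\psi$ is continuous, positive away from $0$, and satisfies $\psi(\delta_tv)=t\psi(v)$. By homogeneity, $\mu_\infty\{\psi=1\}=0$ and $\mu_\infty\{\psi\le1\}>0$. The last assertion now follows from
$$\mu_\lambda\{\psi\le1\}=\lambda^{n/2}|\{\Psi\le\sqrt\lambda\}|.\qquad∎$$

*Proof of Theorem 2.3.* Put $P_L=P_{\phi_L}$. Lemma 3.3 and (4.2) give a constant $K_0$ such that
$$|\lambda^{-a}g_L(\lambda)-P_L(\log\lambda)|\le CL^{K_0}\lambda^{-\gamma/2}.\tag{4.3}$$
With $L=L_0$, Proposition 3.4 now gives $N(\lambda)\le C\lambda^a\log^b\lambda$.

Take $K=(2K_0+1)/\gamma$. For $\lambda\ge L^K$, the right side of (4.3) is at most $CL^{-1/2}$. Proposition 3.4 therefore implies (3.4). Lemma 3.5 gives the expansion, and its coefficient of degree $b$ is
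$$p_b=\lim_{L\to\infty}\int\phi_L\,d\mu_\infty.$$

Since $g_L\le N$, we have $p_b\ge\int\phi_L\,d\mu_\infty$ for every $L\ge L_0$. For large $L$, the function $\phi_L$ is positive near $0$. By homogeneity, $\mu_\infty$ charges every neighborhood of $0$. Thus $p_b>0$.

It remains to identify $p_b$. Let $\mathcal N(L)=L^{-n}\int N^\wedge(v,Q_L,1)\,d\mu_\infty$ and $t=(1-1/L)^{1/2}$. From (2.1), (3.3) and homogeneity,
$$t^{2a}\,\mathcal N(tL)\le\int\phi_L\,d\mu_\infty\le\mathcal N(L).$$
The quantity $tL$ takes every large value, and $t\to1$. Hence $\mathcal N(L)\to p_b$, which is (2.2). ∎

## 5. Sub-Riemannian version of Bohr's formula

We now prove Theorem 2.4. The cells are sub-Riemannian balls, and finite propagation speed decouples them. The type of a cell is recorded by a point of a Grassmannian, an idea used in [AMY].

### 5.1 Cells and their types

Fix an analytic Riemannian volume $d\,{\rm vol}$. Choose $s$ such that the brackets of length at most $s$ span every tangent space. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $s$ on $m$ generators. Take a basis $e_1,\dots,e_p$ of iterated brackets that begins with the generators. Let $d_j$ be the length of $e_j$, and let $X_j$ be the corresponding bracket of vector fields.

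For $0<r\le1$ and $\xi=\sum\xi_je_j$, put $Y_\xi=\sum\xi_jr^{d_j}X_j$. Every bracket of length greater than $s$ is a smooth combination of $X_1,\dots,X_p$. Therefore
$$[Y_\xi,Y_\zeta]=Y_{[\xi,\zeta]}+r\,Y_{E(\xi,\zeta)},\tag{5.1}$$
where $E$ is bilinear, with coefficients smooth on $M\times[0,1]$.

For $I\in\{1,\dots,p\}^n$, let $D_I(x,r)=\det(Y_{e_{i_1}},\dots,Y_{e_{i_n}})(x)$. Define
$$\Lambda=\Big(\sum_ID_I^2\Big)^{1/2},\qquad\theta=\Big(\frac{D_ID_{I'}}{\Lambda^2}\Big)_{I,I'},\qquad\mathcal V(r)=\int_M\frac{d\,{\rm vol}}{\Lambda(x,r)}.$$
These do not depend on local orientations. Let $\Sigma$ be the closure of the range of $\theta$. Call $I$ *admissible* at $(x,r)$ if $\theta_{II}\ge p^{-n}/2$. There is always an $I$ with $\theta_{II}\ge p^{-n}$.

We use four published facts.

(a) For large $\lambda$, $N(\lambda)\asymp\mathcal V(\lambda^{-1/2})$ [FP, NSW].

(b) There are $c,r_0>0$ such that, for $r\le r_0$ and admissible $I$, the map $\Gamma(u)=\exp(\sum_ku_kY_{e_{i_k}})x$ embeds the ball $\{|u|<c\}$ in $M$ [NSW].

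(c) A sum-of-squares operator $S$ on a closed manifold that satisfies Hörmander's condition obeys $\|v\|_{H^{k+\epsilon}}\le C_k(\|Sv\|_{H^k}+\|v\|_{H^k})$ for some $\epsilon>0$. The constants are uniform over families that are bounded in $C^\infty$ and satisfy the bracket condition uniformly [Ko, St].

(d) The wave equation of such an operator has finite propagation speed, bounded in terms of its principal coefficients [Mel].

**Lemma 5.1.** *There are $c_1>0$ and a continuous seminorm $\|\cdot\|_*$ on the Schwartz space with the following property. For every real even Schwartz function $f$ with $\operatorname{supp}\hat f\subset[-c_1,c_1]$, there is a function $\phi_f$ on $\Sigma$, with $C^{1/2}$ norm at most $\|f\|_*$, such that for small $r$,*
$$\Big|\operatorname{Tr}f(r\sqrt{\mathcal L})-\int_M\phi_f(\theta(x,r))\frac{d\,{\rm vol}}{\Lambda(x,r)}\Big|\le\|f\|_*\,r^{1/2}\,\mathcal V(r).$$

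*Proof.* **Step 1: the vector fields in a cell.** Fix $(x,r)$ and an admissible $I$. Identify $u$ with $\sum_ku_ke_{i_k}$, and let $\varphi_t$ be the flow of $Y_u$. By (5.1), $(\varphi_t^*Y_\zeta)(x)=Y_{T_t\zeta}(x)$, where
$$\dot T_t=T_t\big({\rm ad}_u+rE_{\varphi_t(x)}(u,\cdot)\big),\qquad T_0=1.$$
Hence $T_t=e^{t\,{\rm ad}_u}+O(r)$, together with all $u$-derivatives.

Define $\Pi:\mathfrak g\to\mathbb R^n$ by $Y_\zeta(x)=\sum_k(\Pi\zeta)_kY_{e_{i_k}}(x)$. By Cramer's rule, its entries have the form $\theta_{II'}/\theta_{II}$. Let $W(u)$ be the matrix with columns $\int_0^1\Pi T_te_{i_k}\,dt$. The variation formula for flows gives
$$\partial_{u_k}\Gamma=d\varphi_1\int_0^1(\varphi_t^*Y_{e_{i_k}})(x)\,dt,$$
and consequently
$$\Gamma^*Y_\zeta=W^{-1}\Pi T_1\zeta .\tag{5.2}$$

We have $W(0)=1$, and $\Gamma^*Y_{e_{i_k}}=\partial_k$ at the origin. After decreasing $c$, the fields $\Gamma^*Y_{e_j}$, $j\le m$, are therefore bounded in $C^\infty$ and satisfy Hörmander's condition uniformly.

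Let $\hat\omega$ be the density of $\Gamma^*\omega$, normalized to be $1$ at the origin. Since $\operatorname{div}_\omega Y_u=O(r)$, we have $\hat\omega=(1+O(r))\det W$ in $C^\infty$.

Suppose that $I$ is also admissible at $(x',r')$. These formulas show that the two sets of fields and densities differ, in every $C^k$ norm, by $O(\Delta)$, where
$$\Delta=|\theta(x,r)-\theta(x',r')|+r+r'.$$

**Step 2: decoupling the cell.** Regard $\{|u|<c\}$ as a subset of a flat torus. Choose a cutoff $\chi$ supported in this ball and equal to $1$ for $|u|\le3c/4$. Choose $\tilde\chi$ equal to $0$ for $|u|\le c/4$ and to $1$ outside $\{|u|<c/2\}$. On the torus put
$$Z_j=\chi\,\hat\omega^{1/2}(\Gamma^*Y_{e_j})\hat\omega^{-1/2},\qquad S=\sum_{j\le m}Z_j^*Z_j+\sum_{k\le n}(\tilde\chi\partial_k)^*(\tilde\chi\partial_k).$$
On $\{|u|<c/4\}$, the operator $S$ is the unitary transplant of $r^2\mathcal L$. By (d), waves starting near $0$ remain in this ball for $|t|\le c_1$, with $c_1$ uniform.

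Now $f(\sqrt S)=\frac1{2\pi}\int\hat f(t)\cos(t\sqrt S)\,dt$, and the Jacobian of $\Gamma$ at $0$ is $|D_I|$. It follows that
$$\operatorname{Tr}f(r\sqrt{\mathcal L})=\int_Mk_f(x,r)\frac{d\,{\rm vol}}{\Lambda(x,r)},\qquad k_f(x,r)=\theta_{II}^{-1/2}\,f(\sqrt S)(0,0).$$
The function $k_f/\Lambda$ is the diagonal density of $f(r\sqrt{\mathcal L})$, so it does not depend on the choice of $I$.

**Step 3: comparing two cells.** Iterating (c), for each $k$ we find $k'$ such that $\|v\|_{H^k}\le C\|(1+S)^{k'}v\|_2$. Thus $f(\sqrt S):H^{-k}\to H^k$ is bounded by a Schwartz seminorm of $f$, uniformly in $(x,r)$.

Let $S'$ correspond to $(x',r')$. Duhamel's formula reads
$$\cos(t\sqrt S)-\cos(t\sqrt{S'})=-\int_0^t\frac{\sin((t-\tau)\sqrt S)}{\sqrt S}\,(S-S')\cos(\tau\sqrt{S'})\,d\tau.$$
Choose $l$ with $\|v\|_{H^2}\le C\|(1+S')^lv\|_2$. By Step 1,
$$\|f(\sqrt S)-f(\sqrt{S'})\|_{H^{2l}\to L^2}\le C\Delta\|\hat f\|_1.$$
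Interpolate this with the bound from $H^{-2l-2n}$ to $H^{2l+2n}$. We obtain a bound of order $\Delta^{1/2}$ from $H^{-n}$ to $H^n$.

The Dirac mass belongs to $H^{-n}$. Hence, for a Schwartz seminorm $\|\cdot\|_0$,
$$|k_f|\le\|f\|_0,\qquad|k_f(x,r)-k_f(x',r')|\le\|f\|_0\,\Delta^{1/2}.$$
If there is no common admissible $I$, then $\Delta$ is bounded below. In that case the second inequality follows from the first after enlarging the seminorm.

Finally, set
$$\phi_f(\vartheta)=\inf_{x,\ r\le r_0}\Big\{k_f(x,r)+\|f\|_0\big(|\vartheta-\theta(x,r)|^{1/2}+r^{1/2}\big)\Big\}.$$
This function has $C^{1/2}$ norm at most $C\|f\|_0$, and $|\phi_f(\theta(x,r))-k_f(x,r)|\le\|f\|_0\,r^{1/2}$. ∎

### 5.2 Summing over the cells

*Proof of Theorem 2.4.* Take $\Omega=M\times S^1$, and put $r=\sin^2\varsigma$ for $\varsigma\in S^1$. Let
$$\varrho=1/r,\qquad d\mathfrak m=\tfrac12\Lambda^{-1}|\cot\varsigma|\,d\,{\rm vol}\,d\varsigma.$$
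The image of $\mathfrak m$ on $M\times(0,1)$ is $\Lambda^{-1}d\,{\rm vol}\,dr/r$. The data belong to $\mathcal A$, and $cr^{sn}\le\Lambda\le Cr^n$. So Proposition 4.1 applies, with $b\le n$. Put $a=\alpha/2$.

First use a fixed nonzero test function $\Phi=\psi(t)\ge0$ supported in $[1/2,1]$. Since $\mathcal V(r)\asymp\mathcal V(r')$ for $r\asymp r'$, we obtain $\mathcal V(r)\asymp r^{-\alpha}\log^b(1/r)$. By (a),
$$N(\lambda)\asymp\lambda^a\log^b\lambda.\tag{5.3}$$

Fix an even Schwartz function $\varphi\ge0$ with integral $1$ and $\operatorname{supp}\hat\varphi\subset[-c_1,c_1]$. Put
$$F_L=\mathbf 1_{[-L,L]}*\varphi,\qquad\varepsilon=L^{-1/2},\qquad r_\lambda=L/\sqrt\lambda.$$
Choose $\psi_L\ge0$ supported in $[1-\varepsilon/10,1]$, with $\int\psi_L\,dt/t=1$ and Lipschitz constant at most $CL$. Define
$$g_L(\lambda)=\int_0^1\psi_L(r_\lambda/r)\operatorname{Tr}F_L(r\sqrt{\mathcal L})\,\frac{dr}r .$$

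The seminorm $\|F_L\|_*$ is bounded by a power of $L$. Apply Lemma 5.1, and then Proposition 4.1 with $\Phi=\psi_L\phi_{F_L}$. We obtain constants $K_0,\gamma'>0$ and polynomials $P_L$ of degree at most $b$ such that
$$|\lambda^{-a}g_L(\lambda)-P_L(\log\lambda)|\le CL^{K_0}\lambda^{-\gamma'}\qquad(\lambda\ge L^3,\ L\text{ large}).\tag{5.4}$$

Each eigenvalue $\lambda_j$ contributes a number in $[0,1]$ to $g_L(\lambda)$. By the rapid decay of $\varphi$, this number is

- at least $1-C\varepsilon$ if $\lambda_j\le(1-\varepsilon)\lambda$;
- at most $C\varepsilon(\lambda_j/\lambda)^{-a-1}$ if $\lambda_j>(1+\varepsilon)\lambda$.

Summing dyadically with (5.3) gives
$$N((1-\varepsilon)\lambda)-C\varepsilon\lambda^a\log^b\lambda\le g_L(\lambda)\le N((1+\varepsilon)\lambda)+C\varepsilon\lambda^a\log^b\lambda .$$
Together with (5.4), this is (3.4) for large $K$. Lemma 3.5 gives the expansion. By (5.3), $P$ has degree $b$ and positive leading coefficient. ∎

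## 6. Examples

### 6.1 Constant limiting fields

Suppose that $\mu_\infty$ is carried by constant fields. Dominated convergence in (2.2) then gives $\mathcal N_\infty=\int\rho(v)\,\mu_\infty(dv)$, where $\rho(v)$ is the integrated density of states of $v$ at energy $1$. The fields for which this energy is a discontinuity form a null set, by homogeneity.

For $B=0$ we have $\rho=(2\pi)^{-n}\omega_n(1-V)_+^{n/2}$, which is the integrand of (1.1). For $B\ne0$, it is the sum over Landau levels that appears in [CdV].

### 6.2 Sums of monomials

Let $B=0$ and $V=\sum_{m\in\mathcal M}c_mx^m$. Assume that $c_m>0$, that all exponents are even, and that every variable occurs. Up to constants, $\Psi(x)\le R$ means that
$$\prod_i(|x_i|+R^{-1})^{m_i}\le R^2\qquad\text{for all }m\in\mathcal M.$$
Substituting $|x_i|+R^{-1}=R^{u_i-1}$ and using Theorem 2.2 gives
$$a=\tfrac12\max\Big\{\sum_iu_i:\ u\ge0,\ \ m\cdot u\le|m|+2\ \text{ for all }m\in\mathcal M\Big\}.$$
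The integer $b$ is the dimension of the face on which the maximum is attained.

For $V=(x_1\cdots x_n)^2$ we obtain $a=(n+1)/2$ and $b=n-1$. So the bound on $b$ in Theorem 2.2 is attained.

### 6.3 Yang–Mills quantum mechanics

Let $\mathfrak k$ be a compact semisimple Lie algebra, let $q\ge2$, and consider
$$V(X)=\sum_{i<j}|[X_i,X_j]|^2\qquad\text{on }\mathfrak k^q.$$
Suppose that $V$ is invariant under translation in a direction $E$. Evaluate it at $X+tE$, where only the component $X_j$ is nonzero. This gives $[E_i,X_j]=0$ for all $i\ne j$ and all $X_j\in\mathfrak k$, so $E=0$.

Theorem 2.3 therefore applies to $-\Delta+V$ on $L^2(\mathfrak k^q)$ for every such $\mathfrak k$ and $q$.
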